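# Exponential decay outside normally hyperbolic obstacles with glancing trapped rays

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the wave equation outside a smooth compact obstacle in $\mathbb R^n$, with Dirichlet or Neumann boundary conditions. We prove a resonance-free strip, and a resolvent bound with logarithmic loss, when the trapped rays lie in an affine subspace that meets the boundary orthogonally and are hyperbolic in the normal directions. The trapped rays may graze the boundary or glide along it, provided no line touches it to infinite order, and their dynamics inside the subspace is arbitrary. In $\mathbb R^3$ this gives exponential local energy decay outside a solid torus, where we find the optimal high frequency rate, and outside any disjoint balls with coplanar centres, without a no-eclipse or pressure condition.

The proof commutes the equation with operators acting only on the normal variables, at the scale of the uncertainty principle. These operators preserve the boundary condition, so the only input needed at glancing is the propagation theorem of Melrose–Sjöstrand.

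## 1. Introduction

Let $\mathcal O\subset\mathbb R^n$, $n\ge2$, be a compact obstacle with smooth boundary and connected exterior $\Omega$. We consider
$$\partial_t^2\psi-\Delta\psi=0\ \text{ in }\mathbb R\times\Omega,\qquad \psi|_{\partial\Omega}=0\ \text{ or }\ \partial_{\mathsf n}\psi|_{\partial\Omega}=0,\tag{1.1}$$
where $\mathsf n$ is the unit normal pointing into $\Omega$. The example to keep in mind is the solid torus
$$\mathcal O=\Big\{X\in\mathbb R^3:\ \Big(\sqrt{X_1^2+X_2^2}-r_2\Big)^2+X_3^2\le r_1^2\Big\},\qquad 0<r_1<r_2 .\tag{1.2}$$
Its trapped rays are the billiard trajectories of the disc spanning the hole. They are all unstable in the vertical direction. However, they include whispering gallery rays with arbitrarily frequent reflections, and rays that glide forever along the inner equator.

We study (1.1) under the following condition, made precise in Section 2.3:

> (NH): the trapped rays lie in an affine subspace which is orthogonal to $\partial\Omega$ near them, and they are uniformly hyperbolic in the normal directions.

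We prove a resonance-free strip with resolvent bounds (Theorem 1) and deduce exponential decay in odd dimensions (Corollary 1.1). We verify (NH) for a class of obstacles which contains the torus, surfaces of every genus, and any three disjoint balls in $\mathbb R^3$ (Corollary 1.2). For the torus we show that our rate cannot be improved (Theorem 2).

### 1.1. Previous works

Let $\mathcal R(\lambda)=(-\Delta-\lambda^2)^{-1}$. Without trapping, the cut-off resolvent is $O(\lambda^{-1})$ on the real axis, see [DZ, Chapter 4]. Trapping forces a loss [R]. For a general obstacle Burq [B1] proved the bound $e^{C\lambda}$ and logarithmic decay.

Ikawa obtained exponential decay outside two strictly convex bodies [I1], and outside several under a pressure condition [I3]. Burq [B2] deduced the bound $\lambda^{-1}\log\lambda$ in that setting, and Vacossin [Vac] removed the pressure condition in the plane. These works rely on the no-eclipse condition, which makes all reflections of trapped rays uniformly transversal.

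To our knowledge, the best earlier resolvent bound for the torus, and for general balls with coplanar centres, is due to Chandler-Wilde–Spence–Gibbs–Smyshlyaev [CSGS]. It is $O(\lambda)$, for real $\lambda$ and the Dirichlet condition. For the Neumann condition we know only of the bound of [B1]. A short-time parametrix outside the torus is constructed in [QW].

### 1.2. Normally hyperbolic trapping without boundary

In the absence of a boundary, normally hyperbolic trapping was treated by Gérard–Sjöstrand [GS], Wunsch–Zworski [WZ], Nonnenmacher–Zworski [NZ] and Dyatlov [D]. The result closest to ours is [NZ, Theorem 2]. It gives a strip of any width below half the minimal normal expansion rate, with a logarithmic loss on the real axis. We obtain the same width and the same form of bound.

The proof in [NZ] uses the smoothness of the flow, and describes the propagator as a Fourier integral operator. Neither is available at a glancing ray, where the billiard flow is not differentiable.

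### 1.3. The weighted energies

Let $h=1/\operatorname{Re}\lambda$. We choose coordinates $(x,z)$ in which $z$ is normal to the subspace of (NH) and tangential to $\partial\Omega$. The normal linearized flow then has continuous coefficients, even across reflections. Moreover, functions of $Z=h^{-1/2}(z,hD_z)$ preserve the boundary condition, so they can serve as weights in energy estimates.

We split a solution into finitely many waves, each following a single ray for a long but fixed time. Along that ray the coefficients of the commutator are close to scalar functions of time, and the wave can be compared with a metaplectic evolution. A first estimate shows that an outgoing solution decays rapidly in $Z$ near the stable directions. A second uses this decay to gain the square root of the unstable Jacobian.

The comparison with metaplectic operators follows an idea of [NZ]. The norms with cones and wave packets are modelled on those of Baladi–Tsujii [BT] and Faure–Tsujii [FT]. The first estimate is an analogue of Melrose's radial estimate [Me].

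### 1.4. The rough version of the main results

The detailed statements are in Section 5.

**Theorem 1 (rough version).** *Assume (NH), and that no line has contact of infinite order with $\partial\Omega$. Let $\nu>0$ be the minimal normal expansion rate. For each $\gamma<\nu/2$ there are no high frequency resonances in $\operatorname{Im}\lambda\ge-\gamma$, and*
$$\|\chi\mathcal R(\lambda)\chi\|\lesssim \lambda^{-1}\log\lambda\qquad\text{for large real }\lambda.$$
*In odd dimensions the local energy of smooth solutions decays exponentially.*

**Theorem 2 (rough version).** *Outside the torus (1.2), the optimal exponential decay rate, after subtracting finitely many resonant terms, is*
$$\gamma_\star=\frac{\operatorname{arccosh}\sqrt{r_2/r_1}}{2(r_2-r_1)}.\tag{1.3}$$

**Remark 1.1.** Two strictly convex bodies satisfy (NH). Their resonances approach the line $\operatorname{Im}\lambda=-\nu/2$, see [I2, Ge], so the width in Theorem 1 is optimal in general.

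**Remark 1.2.** We do not treat trapped sets outside an affine subspace, such as those of non-symmetric perturbations of the torus. Theorem 2 concerns resolvent bounds and decay rates, and does not locate individual resonances.

## 2. Preliminaries

### 2.1. The resolvent

Fix one of the two boundary conditions, and a ball $B_{R_0}=\{|X|<R_0\}$ containing $\mathcal O$. Put $\Omega_R=\Omega\cap B_R$. The operator $\mathcal R(\lambda):L^2_{\rm comp}\to H^2_{\rm loc}$ continues meromorphically from $\operatorname{Im}\lambda>0$ to $\operatorname{Re}\lambda>0$, and to $\mathbb C$ if $n$ is odd [DZ, Chapter 4]. Its poles are the resonances. They are also the poles of $\chi\mathcal R(\lambda)\chi$ whenever $\chi\in C_c^\infty$ equals $1$ near $\overline{B_{R_0}}$.

### 2.2. The billiard flow

We always assume:

> (F): no straight line has contact of infinite order with $\partial\Omega$.

This holds if $\partial\Omega$ is real analytic, or has definite second fundamental form.

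Let $\Sigma$ be the set of $(X,\Xi)\in\overline\Omega\times\mathbb S^{n-1}$, with $\Xi$ identified with its reflection when $X\in\partial\Omega$. Under (F), the generalized bicharacteristics define a continuous flow $\varphi_t$ on $\Sigma$. On a bounded time interval each ray consists of finitely many segments and gliding geodesic arcs, see [MS], [H, §24.3] and [PS, Chapter 1]. Thus
$$\ddot X=\mathsf n(X)\,d\kappa,\tag{2.1}$$
where $d\kappa\ge0$ is a locally finite measure in time. It has an atom $2\cos\vartheta$ at a reflection with angle of incidence $\vartheta$. On a gliding arc its density is the curvature.

Let $K$ be the compact set of points with bounded orbit, which we assume non-empty. Let $\Gamma$ be the set of points with bounded backward orbit, and put
$$\Gamma_\tau=\varphi_{-\tau}\big(\Gamma\cap\{|X|\le R_0\}\big).$$
From any point with $|X|\ge R_0$, the function $|X|$ increases strictly to infinity in at least one time direction. It follows that $\Gamma$ is closed, that each $\Gamma_\tau$ is compact, and that
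$$\Gamma_{\tau'}\subset\operatorname{int}_\Gamma\Gamma_\tau\quad(\tau'>\tau),\qquad \bigcap_\tau\Gamma_\tau=K.\tag{2.2}$$

### 2.3. The condition (NH)

Write $X=(X',X'')\in\mathbb R^{n-d}\times\mathbb R^d$, with $1\le d\le n-1$, and let $\Pi=\{X''=0\}$. After a rigid motion, we require:

**(NH1)** All trapped rays lie in $\Pi$, and $\mathsf n(X)\in\Pi$ for all $X\in\partial\Omega\cap\Pi$ near their union.

At such points the shape operator $d\mathsf n$ preserves $T(\partial\Omega\cap\Pi)$, and hence also $\Pi^\perp$. Let $\mathsf B(X)$ be its restriction to $\Pi^\perp$. Along the ray through $\rho\in K$ we consider the normal Jacobi equation
$$\ddot e=\mathsf B(X(t))\,e\,d\kappa,\qquad e(t)\in\mathbb R^d,\tag{2.3}$$
with solution operator $\Lambda^0_t(\rho):(e,\dot e)(0+)\mapsto(e,\dot e)(t+)$.

**(NH2)** There are an invariant splitting $\mathbb R^{2d}=E_u(\rho)\oplus E_s(\rho)$, $\rho\in K$, and $C,c>0$ such that
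$$\|\Lambda^0_t|_{E_s}\|+\|\Lambda^0_{-t}|_{E_u}\|\le Ce^{-ct},\qquad t\ge0.$$

Condition (NH) means (NH1) and (NH2). Since $\Lambda_t^0$ is symplectic, $E_u$ and $E_s$ are isotropic and so have dimension $d$. We define
$$\nu=\liminf_{t\to\infty}\frac1t\inf_{\rho\in K}\log\big|\det\Lambda^0_t(\rho)|_{E_u(\rho)}\big|>0.\tag{2.4}$$

### 2.4. Adapted coordinates

Let $x_1$ denote the distance to $\partial\Omega$.

**Lemma 2.1.** *Assume (NH1). A neighbourhood $\mathcal U\subset\overline\Omega$ of the trapped rays has coordinates $(x,z)\in U\times\{|z|<\epsilon_0\}$, with $U$ relatively open in $\Pi\cap\overline\Omega$, such that:*

1. *On $\Pi$ we have $(x,z)=(X',0)$, and the differential of the coordinate map preserves $\Pi$ and $\Pi^\perp$.*
2. *Near $\partial\Omega$ one can write $x=(x_1,x')$ so that $(x_1,x',z)$ are boundary normal coordinates.*

*Proof.* Near the boundary points of the trapped rays write $X=Y+x_1\mathsf n(Y)$ with $Y\in\partial\Omega$. Let $Y_0$ be the point of $\partial\Omega\cap\Pi$ nearest to $Y$, and set
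$$\Psi_1(X)=(Y_0+x_1\mathsf n(Y_0),\,Y'').$$
On $\Pi$ we have $\Psi_1=\mathrm{id}$ and $d\Psi_1=I\oplus(I+x_1\mathsf B)^{-1}$. Take $\Psi=\chi(x_1)\Psi_1+(1-\chi(x_1))\,\mathrm{id}$, where $0\le\chi\le1$ has small support and equals $1$ near $0$. On $\Pi$ this map is the identity and has invertible differential. It is therefore a diffeomorphism near the trapped rays, and it has both properties. ∎

### 2.5. The normal cocycle

Let $p(x,z,\xi,\zeta)=\frac12|\Xi|^2$. Near the boundary,
$$p=\tfrac12\xi_1^2+p'(x,z,\xi',\zeta).\tag{2.5}$$
The set $\{z=\zeta=0\}$ is invariant under free motion, so $\nabla_{z,\zeta}p$ vanishes there. With $J=\begin{pmatrix}0&I\\-I&0\end{pmatrix}$ we obtain
$$J\nabla_{z,\zeta}p=A\binom z\zeta,\qquad A=J\int_0^1(\nabla^2_{z,\zeta}p)(x,\sigma z,\xi,\sigma\zeta)\,d\sigma.\tag{2.6}$$
By (2.5), $A$ is independent of $\xi_1$ near the boundary. Hence it is a *continuous* function on $\Sigma$ over $\mathcal U$. Along any ray segment over $\mathcal U$ we define symplectic matrices by
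$$\partial_t\Lambda_t(\rho)=A(\varphi_t\rho)\Lambda_t(\rho),\qquad\Lambda_0=I.$$

**Lemma 2.2.** *Over $K$, the cocycles $\Lambda_t$ and $\Lambda_t^0$ are conjugate by matrices which are bounded together with their inverses.*

*Proof.* By Lemma 2.1 we have $X'=x+\frac12\mathsf C(x)[z,z]+O(|z|^3)$ and $X''=L(x)z+O(|z|^2)$. The linearized change of normal variables is therefore
$$H(x,\xi)(z,\zeta)=\big(Lz,\ L^{-T}(\zeta-(\xi\cdot\mathsf C)z)\big).$$
It conjugates the linearized free flows, that is, $\xi\cdot\partial_xH+HA=A_0H$, where $A_0(e,\dot e)=(\dot e,0)$.

The matrix $H$ is affine in $\xi$, and $d\xi=\mathsf n\,d\kappa$ along a trapped ray. If $\dot Z=AZ$ with $Z=(z,\zeta)$, it follows that
$$d(HZ)=A_0HZ\,dt-\big(0,\ L^{-T}(\mathsf n\cdot\mathsf C)z\big)\,d\kappa.$$
Differentiating $x_1(X(x,z))=0$ twice in $z$, for $x\in\partial\Omega$, gives $\mathsf n\cdot\mathsf C=-L^T\mathsf BL$. Thus $HZ$ solves (2.3). ∎

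We may therefore replace $\Lambda^0$ by $\Lambda$ in (NH2) and (2.4). Since $\Lambda$ is continuous, so is its hyperbolic splitting.

### 2.6. The stable cones

Extend the projections $\pi_s$ and $\pi_u=I-\pi_s$ continuously, as matrices, to a neighbourhood of $K$. Writing $Z=(y,\eta)\in\mathbb R^{2d}$, define
$$\mathcal C_\rho(\alpha)=\{Z:\ |\pi_u(\rho)Z|<\alpha|\pi_s(\rho)Z|\}.$$

**Lemma 2.3.** *Let $0<\gamma'<\nu/2$. There are $T_1\ge1$ and $\tau$ such that $\Gamma_\tau$ lies in this neighbourhood and over $\mathcal U$, and the following hold.*

*(a) If $\rho'=\varphi_{T_1}\rho\in\Gamma_\tau$ and $\Lambda_{T_1}(\rho)Z\in\mathcal C_{\rho'}(5)$, then $Z\in\mathcal C_\rho(1)$ and $|Z|\ge4|\Lambda_{T_1}(\rho)Z|$.*

*(b) If $T=jT_1$, $j\ge1$, and $\varphi_T\rho\in\Gamma_\tau$, then $\Lambda_T(\rho)=O_1\operatorname{diag}(L,L^{-1})O_2$. Here $O_1,O_2$ are orthogonal and symplectic, $L$ is diagonal, and*
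$$L\ge2^j,\qquad\det L\ge e^{2\gamma'T},\qquad O_2^{-1}\{y=0\}\subset\mathcal C_\rho(1)\cup\{0\}.$$

*Proof.* Over $K$, for large $T_1$, hyperbolicity gives (a) and the following facts, all with room to spare:

- $|\Lambda_{T_1}Z|\ge2|Z|$ for $Z\notin\mathcal C_\rho(1)$.
- There are $d$-planes disjoint from $\mathcal C_\rho(1)$, and $\Lambda_{T_1}$ expands volume on each of them by at least $e^{2\gamma'T_1}$.

For the second fact, note that $\pi_u$ maps such a plane onto $E_u$ with bounded inverse, and use (2.4). By continuity and (2.2), all of this persists over $\Gamma_\tau$ for large $\tau$.

By (a), the complements of the cones $\mathcal C(1)$ are forward invariant, so the two facts can be iterated. Take the symplectic singular value decomposition of $\Lambda_T(\rho)$, with $L\ge1$. The existence of an expanded $d$-plane gives the bounds on $L$ and $\det L$. Finally, $\Lambda_T$ does not expand vectors of $O_2^{-1}\{y=0\}$, so the non-zero ones lie in $\mathcal C_\rho(1)$. ∎

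## 3. The propagation theorem of Melrose–Sjöstrand

From now on $h$ runs through a sequence with $h_{j+1}\le h_j/2$. Functions may depend on $h$, and estimates are claimed for small $h$. We set
$$P=-\tfrac12h^2\Delta,\qquad\mathcal L=\partial_t+\tfrac ih\big(P-\tfrac12\big).$$
A smooth function $v$ on $\mathbb R\times\overline\Omega$, or on $\overline\Omega$, is *tempered* if on each compact set $\partial_t^k(h\partial_X)^\alpha v=O(h^{-N})$, with $N$ independent of $k$ and $\alpha$. It is *negligible* if all these derivatives are $O(h^\infty)$. By interpolation, a tempered function which is $O(h^\infty)$ in $L^2_{\rm loc}$ is negligible.

### 3.1. Test operators

A *test operator* is an operator $Q=a(X,hD)\chi$, written either in a chart of $\Omega$ or in boundary normal coordinates. Here $a$ is a symbol of order zero with compact support in the base, and $\chi$ is a cut-off equal to $1$ near that support. In boundary normal coordinates $a$ must be independent of $\xi_1$. We denote by $\operatorname{supp}Q\subset\Sigma$ the image of $\operatorname{supp}a\cap\{|\Xi|=1\}$.

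A tempered $v$ is *carried by* a closed set $S\subset\mathbb R\times\Sigma$ if $Qv$ is negligible for $t\in I$ whenever $I$ is compact and $I\times\operatorname{supp}Q$ misses $S$. The definition for functions of $X$ alone is the same. If $f$ is carried by $S$, then $Qf$ is carried by $S\cap\operatorname{supp}Q$, by the standard calculus [Z].

**Lemma 3.1.** *(a) Let $S_0\subset\Sigma$ be compact. There are finite families of test operators $Q_k$, with arbitrarily small supports meeting $S_0$, such that:*

- *if $f$ is carried by $S$, then $f-\sum Q_kf$ is carried by a closed subset of $S\setminus S_0$;*
- *in each chart of a fixed finite atlas, the symbols satisfy $\sum|a_k|^2\le1$;*
- *the family splits into $N_0$ subfamilies with pairwise disjoint supports, where $N_0$ does not depend on the size of the supports.*

*(b) If $f,g$ are carried by disjoint sets and $f$ is supported in a fixed compact set, then $\langle f,g\rangle=O(h^\infty)$.*

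*Proof.* Take a partition of unity in the base, subordinate to the atlas and to the sets $\{x_1<2\epsilon\}$ and $\{x_1>\epsilon\}$. Multiply it by the usual partition attached to a grid of mesh $\epsilon$. Use the tangential positions and momenta on the first set, and all variables on the second. Discard the operators whose support misses $S_0$. The grid can be coloured with a number of colours depending only on $n$. This proves (a).

For (b), take such a partition over the support of $f$, so fine that each $\operatorname{supp}Q_k$ misses one of the two carriers. Then $\langle Q_kf,g\rangle=\langle f,Q_k^*g\rangle=O(h^\infty)$. ∎

### 3.2. Propagation

We use the following theorem of [MS]. Let $V$ satisfy the Dirichlet or Neumann condition for the wave operator $\Box$ on a cylinder, with $\Box V$ normally regular (the class $\mathcal N$ of [H, §18.3]). Then $\mathrm{WF}_b(V)\setminus\mathrm{WF}_b(\Box V)$ lies in the characteristic set. It is a union of generalized bicharacteristics, maximally extended in the complement of $\mathrm{WF}_b(\Box V)$.

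For the Dirichlet condition this formulation is [H, Theorem 24.5.3]. For the Neumann condition, a source which is microlocally smooth at a given point can be solved away near that point by [Vas, §8]. This reduces the statement to the case of a smooth source.

**Proposition 3.2.** *Let $v$ be tempered and satisfy the boundary condition.*

*(a) Over any relatively open subset of $\overline\Omega$ where $\mathcal Lv$ is negligible, $v$ has a smallest carrier $\mathrm{WF}(v)$. It is a union of maximal curves $t\mapsto(t,\varphi_t\rho)$.*

*(b) Suppose that $v=0$ for $t\le-1$. Suppose also that, up to a negligible error, $\mathcal Lv$ is a finite sum of terms obtained from a solution as in (a) by applying test operators and a cut-off in $t$. If $\mathcal Lv$ is carried by $S\subset\{t\ge-1\}$, then $v$ is carried by the forward flow-out of $S$.*

*Proof.* We use a lacunary sum, as in [L]. Put $V(\sigma,t,X)=\sum_je^{i\sigma/h_j}v_{h_j}(t,X)$. On each term, $-2ih^{-1}\mathcal L$ acts as
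$$\Box=2D_\sigma D_t-D_\sigma^2-\Delta,$$
which is the wave operator on $\mathbb R^2\times\Omega$ in linear coordinates. In (a), $\Box V$ is smooth. In (b) it is normally regular, because that class contains the solutions in (a) and is preserved by tangential and interior pseudodifferential operators.

All $\partial_t^kV$ have the same local Sobolev order, so the frequency dual to $t$ vanishes on $\mathrm{WF}_b(V)$. There the generalized bicharacteristics project to the curves $(t,\varphi_t\rho)$.

Finally, a test operator acts on $V$ as $a(X,D/D_\sigma)\chi$. By lacunarity, the resulting sum is smooth exactly when its terms are negligible. So the carriers of $v$ are the closed sets containing the projection of $\mathrm{WF}_b(V)$, and the quoted theorem gives both statements. ∎

### 3.3. Outgoing solutions

Let $\operatorname{Re}\lambda=h^{-1}$, with $\operatorname{Im}\lambda$ bounded, and put $\omega=(h^2\lambda^2-1)/2h$. Then $\omega$ is bounded and $\operatorname{Im}\omega=\operatorname{Im}\lambda$. Where $(\Delta+\lambda^2)u$ is negligible, so is $\mathcal L(e^{-i\omega t}u)$. There $u$ has a smallest carrier $\mathrm{WF}(u)\subset\Sigma$, which is invariant under the flow.

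**Lemma 3.3.** *Let $u=\mathcal R(\lambda)f$, with $f$ tempered and supported in $B_{R_0}$. Suppose that $\|u\|_{L^2(\Omega_{R_0+2})}=O(h^{-N})$. Then $u$ is tempered, and $\mathrm{WF}(u)$ has no point with $|X|\ge R_0+2$ and $X\cdot\Xi\le0$.*

*Proof.* Let $\chi_0\in C_c^\infty(B_{R_0+1})$ equal $1$ near $\overline{B_{R_0}}$. Then $(1-\chi_0)u=\mathcal R_0(\lambda)[\Delta,\chi_0]u$, where $\mathcal R_0$ is the free resolvent. Off the diagonal, its kernel is $e^{i\lambda|X-Y|}$ times a symbol in $\lambda$. This and elliptic regularity show that $u$ is tempered. By non-stationary phase, at $|X|\ge R_0+2$ only the directions $(X-Y)/|X-Y|$ with $|Y|\le R_0+1$ occur. ∎

## 4. The wave packet transform in the normal variables

### 4.1. Definitions

Let $\varrho\,dx\,dz$ be the Euclidean volume on $\mathcal U$. Let $f$ be carried by a compact set over $\mathcal U$, and let $\chi\in C_c^\infty(\mathcal U)$ equal $1$ near its projection. Up to a negligible error, we identify $f$ with
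$$y\mapsto h^{d/4}(\chi\varrho^{1/2}f)(\cdot,h^{1/2}y),$$
a function on $\mathbb R^d$ with values in $\mathcal H=L^2(U)$. Over $\mathcal U$ we use only charts which are products of a chart of $U$ with the coordinate $z$.

For $Z=(y,\eta)$, put
$$\phi_Z(y')=\pi^{-d/4}e^{i\eta\cdot y'-|y'-y|^2/2},\qquad Vf(Z)=(2\pi)^{-d/2}\int f\,\overline{\phi_Z}\,dy'\in\mathcal H.$$
The map $V$ is an $L^2$ isometry. We write $\mathrm{Op}(b)=b^w(y,D_y)$ for the Weyl quantization.

A *weight* is a positive function $w(Z)$ such that $w(Z)\le C\langle Z-Z'\rangle^Cw(Z')$ and $h^C\le w(0)\le h^{-C}$, uniformly in $h$ and any other parameters. We write $b\in S(w)$ if $|\partial^\alpha b|\le C_\alpha w$ for all $\alpha$. With $G=\pi^{-d}e^{-|Z|^2}$, we have
$$\|f\|_w^2:=\int w\,\|Vf\|_{\mathcal H}^2\,dZ=\langle\mathrm{Op}(w*G)f,f\rangle.\tag{4.1}$$
For $w=\langle Z\rangle^{-2s}$ we write $\|f\|_{-s}$.

### 4.2. Basic estimates

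**Lemma 4.1.** *Let $w$ be a weight.*

*(a) If $b\in S(w)$, possibly operator valued, then $|\langle\mathrm{Op}(b)f,g\rangle|\le C\|f\|_w\|g\|_w$.*

*(b) Let $Q_k$ be finitely many test operators over $\mathcal U$, with $\sum|a_k|^2\le M^2$ in each chart, where $M>0$. Then*
$$\Big(\sum_k\|VQ_kf(Z)\|^2\Big)^{1/2}\le C_0M\|Vf(Z)\|+C_Nh^{1/2}\int\langle Z-Z'\rangle^{-N}\|Vf(Z')\|\,dZ',\tag{4.2}$$
*where $C_0$ depends only on the atlas. In particular, for small $h$,*
$$\sum_k\|Q_kf\|_w^2\le(2C_0M)^2\|f\|_w^2.\tag{4.3}$$

*(c) Let $f$ be carried by a compact set over $\mathcal U$, and let $b\in S(w)$ be scalar. Then $\mathrm{Op}(b)f$ is carried by the same set. For a fixed $C_1$ we also have*
$$\|Vf(Z)\|=O(h^\infty\langle Z\rangle^{-\infty})\quad\text{for }|Z|\ge C_1h^{-1/2},\tag{4.4}$$
$$\|hD_xf\|_w\le h^{-1/16}\|f\|_w+O(h^\infty).\tag{4.5}$$

*Proof.* Integration by parts gives the standard bound
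$$\|\langle\mathrm{Op}(b)\phi_{Z'},\phi_Z\rangle\|\le C_Nw(Z)\langle Z-Z'\rangle^{-N},$$
see [Gr]. Schur's test then gives (a).

In (b), the column $(Q_k)$ equals $\mathrm{Op}(q(h^{1/2}Z))$ for an operator valued $q$ with bounded derivatives. The semiclassical $L^2$ bound in $x$ gives $\|q\|\le C_0M$ for small $h$. Apply the displayed bound to $q(h^{1/2}\cdot)-q(h^{1/2}Z)$, which belongs to $h^{1/2}S(\langle\cdot-Z\rangle)$. This gives (4.2), and Schur's test gives (4.3).

For (c), let $Q,\tilde Q$ be test operators with supports missing the carrier, where the symbol of $\tilde Q$ is $1$ near that of $Q$. Each term in their composition with $\mathrm{Op}(b)$ gains $h^{1/2}$, so $Q\,\mathrm{Op}(b)(1-\tilde Q)=O(h^\infty)$. This proves the first claim. The bound (4.4) holds because $(z,\zeta)$ is bounded on the carrier. For (4.5), apply to $g=Vf(Z)$ the interpolation inequality
$$\|hD_xg\|\le h^{-1/16}\|g\|+C_kh^{(k-1)/16}\|g\|_{H^k_h},$$
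and use that $f$ is tempered. ∎

### 4.3. The metaplectic estimate

For a symplectic matrix $\Lambda$, let $\mathsf M_\Lambda$ be the metaplectic operator, so that $\mathsf M_\Lambda^*\mathrm{Op}(b)\mathsf M_\Lambda=\mathrm{Op}(b\circ\Lambda)$.

**Lemma 4.2.** *Let $\Lambda=\Lambda_T(\rho)$ be as in Lemma 2.3(b). Let $s>d$ satisfy $2^{-s}\le e^{-\gamma'T_1}$. Suppose that $w\ge c\langle Z\rangle^{-2s}$ everywhere and $w\ge c\langle Z\rangle^{2d+2}$ on $\mathcal C_\rho(2)$. Then*
$$\|\mathsf M_\Lambda f\|_{-s}\le Ce^{-\gamma'T}\|f\|_w,$$
*with $C$ independent of $T$ and $\rho$.*

*Proof.* For orthogonal symplectic $O$ we have $\|V\mathsf M_Of(OZ)\|=\|Vf(Z)\|$. So we may assume $O_1=O_2=I$, and then $\mathsf M_\Lambda f(y)=(\det L)^{-1/2}f(L^{-1}y)$. The cone $\mathcal C_\rho(2)$ now contains $\{|y|<c'|Z|\}$, for a uniform $c'>0$. Hence, everywhere,
$$w\ge c''\big(\langle y\rangle^{-2s}+e^{-|y|^2/4}\langle Z\rangle^{2d+2}\big).\tag{4.6}$$

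Plancherel's theorem in $\eta$ gives $\int\langle y\rangle^{-2s}\|Vg\|^2dZ\asymp\int\langle y\rangle^{-2s}\|g(y)\|^2dy$. Therefore
$$\|\mathsf M_\Lambda f\|_{-s}^2\le C\int\langle Ly\rangle^{-2s}\|f(y)\|^2dy\le\frac C{\det L}\sup_{|y|\le1}\|f(y)\|^2+C4^{-js}\int\langle y\rangle^{-2s}\|f(y)\|^2dy.$$
By (4.6), the last integral is at most $C\|f\|_w^2$. From $f=V^*Vf$, Cauchy–Schwarz and (4.6),
$$\sup_{|y|\le1}\|f(y)\|\le C\int e^{-|y|^2/4}\|Vf\|\,dZ\le C\|f\|_w.$$
Both $(\det L)^{-1}$ and $4^{-js}$ are at most $e^{-2\gamma'T}$. ∎

## 5. The main Theorems

All statements hold for both boundary conditions.

**Theorem 1 (detailed version).** *Assume (F) and (NH), and let $\nu$ be as in (2.4). Let $0<\gamma<\nu/2$ and $\chi\in C_c^\infty(\mathbb R^n)$. There are $\lambda_0,M,C$ such that $\mathcal R(\lambda)$ has no poles in $\{\operatorname{Re}\lambda\ge\lambda_0,\ -\gamma\le\operatorname{Im}\lambda\le0\}$, and in this region*
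$$\|\chi\mathcal R(\lambda)\chi\|_{L^2\to L^2}\le C|\lambda|^{-1+M|\operatorname{Im}\lambda|}\log|\lambda|.\tag{5.1}$$

The proof is in Section 7.

**Corollary 1.1.** *Assume in addition that $n$ is odd. There are only finitely many resonances $\lambda_j$ with $\operatorname{Im}\lambda_j\ge-\gamma$, and they all have $\operatorname{Im}\lambda_j<0$. Suppose that none lies on $\operatorname{Im}\lambda=-\gamma$. Then for each $R$ there are $k,C$ with the following property. If the data $\psi_0,\psi_1$ of (1.1) lie in the domain of $\Delta^k$ and are supported in $B_R$, then for $t>0$*
$$\Big\|\psi(t)-\sum_{\operatorname{Im}\lambda_j>-\gamma}e^{-i\lambda_jt}p_j(t)\Big\|_{H^1(\Omega_R)}\le Ce^{-\gamma t}\big(\|\psi_0\|_{H^{2k}}+\|\psi_1\|_{H^{2k}}\big).\tag{5.2}$$
*Here the $p_j$ are polynomials in $t$ whose coefficients are bounded linear functions of the data. The same bound holds for the time derivative. In particular, the local energy decays exponentially.*

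**Corollary 1.2.** *Let $f\in C^\infty(\mathbb R^{n-d})$ have $0$ as a regular value, with $\{f\ge0\}$ compact. Suppose that*
$$\mathcal O=\{|X''|^2\le f(X')\}\tag{5.3}$$
*is trapping and satisfies (F). Then it satisfies (NH), and*
$$\nu\ge\frac d{2D}\log\big(1+\sqrt{D\mathsf b_0}\big),\qquad D=\operatorname{diam}\mathcal O,\quad\mathsf b_0=\min_{f=0}\frac2{|\nabla f|}.$$

The proofs are in Section 8.

**Remark 5.1.** The class (5.3) contains the torus and real analytic surfaces of every genus. It also contains every finite union of disjoint closed balls centred on $\Pi$: take $f=\max_i(a_i^2-|X'-c_i|^2)$, smoothed where it is negative. In that case $\mathsf b_0=1/\max a_i$, so the lower bound for $\nu$ does not depend on the number of balls.

**Theorem 2 (detailed version).** *For the torus (1.2) we have $\nu/2=\gamma_\star$, see (1.3). Moreover, there is a sequence with $\operatorname{Re}\lambda_j\to\infty$ and $\operatorname{Im}\lambda_j\to-\gamma_\star$ such that the estimate*
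$$\|\mathcal R(\lambda_j)g\|_{L^2(\Omega_{R_0+2})}\le|\lambda_j|^k\|g\|_{H^k},\qquad g\in C_c^\infty(\Omega_{R_0}),\tag{5.4}$$
*holds for no $k$ along any subsequence. Consequently Theorem 1 and Corollary 1.1 apply for every $\gamma<\gamma_\star$, and their conclusions fail for every $\gamma>\gamma_\star$.*

The proof is in Section 9.

## 6. The estimates along a single ray: Theorem 6.2

Fix $\gamma',T_1,\tau$ as in Lemma 2.3, $s$ as in Lemma 4.2, and a bounded sequence $\omega$. Let $T\ge1$ and $\varphi_T\rho\in\Gamma_\tau$. For $-1\le t\le T$ put
$$A(t)=A(\varphi_t\rho),\qquad\Lambda(t)=\Lambda_{T-t}(\varphi_t\rho).$$
Any function of $\Lambda(t)Z$ is annihilated by $\partial_t+A(t)Z\cdot\nabla$. For $0<\delta<1$, let $\theta$ be smooth and non-decreasing, equal to $0$ for $t\le-\delta$ and to $1$ for $t\ge0$.

**Definition.** Let $f$ be carried by a compact set over $\mathcal U$. An *$(\epsilon,\delta)$-wave along $\rho$ with datum $f$* is a tempered $v$ which satisfies the boundary condition and
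$$\mathcal Lv=\theta'(t)e^{-i\omega t}f,\qquad v=0\ \text{ for }t\le-\delta,$$
and which, for $t\le T$, is carried by a compact set over $\mathcal U$ on which $|A-A(t)|\le\epsilon$.

### 6.1. The energy identity

**Proposition 6.1.** *Let $v$ be an $(\epsilon,\delta)$-wave and $w(t)$ a family of weights. Let $b(t,Z)$ be real, with $b$, $\partial_tb$ and all $Z_j\partial_ib$ in $h^{-1/8}S(w)$. Then*
$$\begin{aligned}\frac d{dt}\langle\mathrm{Op}(b)v,v\rangle={}&\big\langle\mathrm{Op}\big(\partial_tb+A(t)Z\cdot\nabla b\big)v,v\big\rangle+\sum_{i,j}\langle E_{ij}v,\mathrm{Op}(Z_j\partial_ib)v\rangle\\&+2\operatorname{Re}\langle\mathrm{Op}(b)\mathcal Lv,v\rangle+O(h^{1/4})\|v\|_w^2+O(h^\infty),\end{aligned}\tag{6.1}$$
*where each operator $E_{ij}(t)$ satisfies (4.2), with $M$ a fixed multiple of $\epsilon$.*

The proof is in Appendix A.

### 6.2. The main estimates

**Theorem 6.2.** *Let $T\ge1$ and $0<r<1/4$. If $\epsilon$ and $\delta$ are small enough, uniformly in $\rho$, then every $(\epsilon,\delta)$-wave satisfies the following, with $\Lambda=\Lambda_T(\rho)$.*

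*(a) $\|v(T)\|_{-s}\le2\|\mathsf M_\Lambda f\|_{-s}+O(h^\infty)$.*

*(b) For each $N$ there is $R_N$ such that, if $|Z_0|\le2$ and $R_N\le R\le C_1h^{-1/2}$, there are weights $w(t)$ with*
$$\|v(T)\|_{w(T)}\le C\sup_{-\delta\le t\le0}\|f\|_{w(t)}+O(h^\infty),$$
$$w(T)\ge c\,1_{B(RZ_0,rR)},\qquad w(t)\le1_{\Lambda^{-1}B(RZ_0,2rR)}+R^{2s-2N}\langle Z\rangle^{-2s}\quad(-\delta\le t\le0).$$
*The constants $C,c>0$ do not depend on $N$ or $R$. The weights and the error are uniform in $R$.*

*Proof.* (a) Take $w=\langle Z\rangle^{-2s}$ and $b(t)=(w*G)\circ\Lambda(t)$. By (4.1),
$$\mathsf e(t)^2:=\langle\mathrm{Op}(b)v,v\rangle=\|\mathsf M_{\Lambda(t)}v\|_{-s}^2.$$
By Lemma 4.1(a), applied with $\Lambda(t)$ and with its inverse, $\mathsf e(t)$ is comparable to $\|v\|_{-s}$, with constants depending on $T$.

The first term on the right of (6.1) vanishes. The second is at most $C_T\epsilon\|v\|_{-s}^2$, by Lemma 4.1(a) and (4.3). Thus
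$$\frac d{dt}\mathsf e^2\le\big(C_T\epsilon+o(1)\big)\mathsf e^2+2\theta'|e^{-i\omega t}|\,\|\mathsf M_{\Lambda(t)}f\|_{-s}\,\mathsf e+O(h^\infty).$$
On the support of $\theta'$ we have $b(t)-b(0)=O_T(\delta)$ in $S(w)$. Hence $\|\mathsf M_{\Lambda(t)}f\|_{-s}\le(1+C_T\delta)\|\mathsf M_\Lambda f\|_{-s}$ there. Since $\int\theta'=1$ and $\mathsf e(T)=\|v(T)\|_{-s}$, Grönwall's inequality gives (a).

(b) Let $\chi$ be smooth and non-decreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
$$q(t,Z)=\frac{|\Lambda(t)Z-Z_0|^2}{r^2}+\frac{t-T}{T+1},\qquad w_1=R^{-2N\chi(q(t,Z/R))},\qquad w=w_1\langle Z/R\rangle^{-2s}.$$
Where $q<2$ we have $|\Lambda(t)Z-Z_0|<\sqrt3\,r$. For small $\delta$, the two stated bounds on $w$ follow. The $w(t)$ are weights uniformly in $R$, because
$$|\log w_1(Z)-\log w_1(Z')|\le C_N\min\Big(\frac{|Z-Z'|}R,1\Big)\log R\le C_N\log(2+|Z-Z'|).$$

Since $\log R=O(\log h^{-1})$, Proposition 6.1 applies to $b=w*G$. We have $Z_j\partial_ib=(Z_j\partial_iw-\frac12\partial_i\partial_jw)*G$. Using (4.1) and (4.2), we obtain
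$$\begin{aligned}\frac d{dt}\|v\|_w^2\le{}&\int\Big(\partial_tw+A(t)Z\cdot\nabla w+C\epsilon|Z||\nabla w|+C|\nabla^2w|\Big)\|Vv\|^2dZ\\&+o(1)\|v\|_w^2+2\|\mathcal Lv\|_w\|v\|_w+O(h^\infty),\end{aligned}$$
with $C$ independent of $N$. The convolution term of (4.2) is part of the $o(1)$, since $h^{1/2}|Z||\nabla w|=o(1)w$.

Where $\chi'(q)\ne0$ we have $|Z||\nabla q|\le C_{T,r}$. Hence
$$\partial_tw_1+A(t)Z\cdot\nabla w_1+C\epsilon|Z||\nabla w_1|\le-2N\log R\ \chi'(q)\Big(\frac1{T+1}-CC_{T,r}\epsilon\Big)w_1\le0,$$
if $\epsilon$ is small, independently of $N$ and $R$. The factor $\langle Z/R\rangle^{-2s}$ contributes at most $Cw$. Also $|\nabla^2w|\le C_N(R^{-1}\log R)^2w\le w$ for $R\ge R_N$. Grönwall's inequality now gives (b). ∎

## 7. Proof of Theorem 1

Fix $\gamma<\gamma'<\nu/2$, and then $T_1,\tau,s$ as in Section 6. The main step is the following.

**Proposition 7.1.** *Let $\operatorname{Re}\lambda=h^{-1}$ and $-\gamma\le\operatorname{Im}\lambda\le1$. Let $u$ be tempered and satisfy the boundary condition. If $(\Delta+\lambda^2)u$ is negligible and $\mathrm{WF}(u)\subset\Gamma$, then $u$ is negligible.*

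We prove it in Sections 7.1–7.3.

### 7.1. The decomposition into waves

Apply Lemma 3.1 to $S_0=\Gamma_{\tau+1}$, and call the resulting operators $Y_l$. By (2.2), we may take their supports so small that they lie over $\mathcal U$ and $\Gamma\cap\operatorname{supp}Y_l\subset\Gamma_\tau$. We may also assume that there are open cones $\mathcal C_l$ with
$$\mathcal C_\rho(3)\subset\mathcal C_l\subset\mathcal C_\rho(4)\qquad\text{for all }\rho\in\operatorname{supp}Y_l.$$
The $Y_l$ stay fixed. We set
$$\mathcal E=\sum_l\|Y_lu\|_{-s}.$$

**Lemma 7.2.** *Let $T\ge1$ and $\epsilon>0$. There is a family $Q_k$ as in Lemma 3.1 such that, for all small $\delta$ and each $l$,*
$$e^{-i\omega T}Y_lu=\sum_{(k,l')\in\mathcal I_l}Y_lv_{kl'}(T)+\text{negligible}.\tag{7.1}$$
*Each $v_{kl'}$ in the sum is an $(\epsilon,\delta)$-wave with datum $Q_kY_{l'}u$, along some $\rho\in\operatorname{supp}Y_{l'}$ with $\varphi_T\rho\in\Gamma\cap\operatorname{supp}Y_l$. For fixed $l,l'$,*
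$$\Big\|\sum_kv_{kl'}(T)\Big\|_{-s}^2\le N_0\sum_k\|v_{kl'}(T)\|_{-s}^2+O(h^\infty),\tag{7.2}$$
*where the sums run over $(k,l')\in\mathcal I_l$.*

*Proof.* Take the $Q_k$ from Lemma 3.1 with $S_0=\Gamma_\tau$, and define
$$v_{kl'}(t)=\int_0^\infty\theta'(t-t')e^{-i\omega(t-t')}e^{-it'(P-1/2)/h}\,Q_kY_{l'}u\,dt'.$$
Every $t$-derivative of $v_{kl'}$ is bounded in $L^2$ by a multiple of $\|Q_kY_{l'}u\|$. Thus $v_{kl'}$ takes values in the domain of $P$ and solves the required equation. By elliptic regularity it is tempered.

Put $S_{kl'}=\Gamma\cap\operatorname{supp}Q_k\cap\operatorname{supp}Y_{l'}$. By Proposition 3.2(b), $v_{kl'}(t)$ is carried by $\bigcup_{t\le t'\le t+\delta}\varphi_{t'}S_{kl'}$.

The difference $\theta e^{-i\omega t}u-\sum v_{kl'}$ vanishes for $t\le-\delta$. Up to a negligible error its source is $\theta'e^{-i\omega t}(u-\sum Y_{l'}u)$, which is carried by a closed subset of $\Gamma\setminus\Gamma_{\tau+1}$. At time $T\ge1$ the difference is therefore carried by a closed subset of $\Gamma\setminus\Gamma_\tau$. Applying $Y_l$ makes it negligible.

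Let $\mathcal I_l$ be the set of $(k,l')$ for which some $\rho\in S_{kl'}$ has $\varphi_T\rho\in\operatorname{supp}Y_l$. For small $\delta$, the other terms $Y_lv_{kl'}(T)$ are negligible. This gives (7.1). The flow and $A$ are uniformly continuous on compact sets. So the retained terms are $(\epsilon,\delta)$-waves, once the supports of the $Q_k$ and $\delta$ are small.

Finally, $\varphi_T$ is a homeomorphism. Hence for small $\delta$, within each of the $N_0$ subfamilies, the $v_{kl'}(T)$ have disjoint carriers. By (4.1), Lemma 4.1(c) and Lemma 3.1(b), they are orthogonal for $\|\cdot\|_{-s}$ up to $O(h^\infty)$. This gives (7.2). ∎

### 7.2. Rapid decay in the stable cones

Define the weights
$$w_l(Z)=\langle Z\rangle^{-2s}\big\langle\operatorname{dist}(Z,\mathbb R^{2d}\setminus\mathcal C_l)\big\rangle^{2s+2d+2}.$$
They satisfy the assumptions of Lemma 4.2, uniformly for $\rho\in\operatorname{supp}Y_l$.

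**Lemma 7.3.** *We have $\|Y_lu\|_{w_l}\le C\mathcal E+O(h^\infty)$.*

*Proof.* For dyadic $R\ge1$, put
$$m(R)^2=\max_l\int_{\mathcal C_l\cap\{R\le|Z|\le2R\}}\|VY_lu\|^2\,dZ.$$
Choose $r<1/4$ such that $B(Z_0,2r)\subset\mathcal C_{\rho'}(5)$ whenever $\rho'\in\Gamma_\tau$, $Z_0\in\mathcal C_{\rho'}(4)$ and $1\le|Z_0|\le2$. Cover each $\mathcal C_l\cap\{1\le|Z|\le2\}$ by finitely many balls $B(Z_0,r)$ centred in it.

Apply Lemma 7.2 with $T=T_1$, and with $\epsilon,\delta$ as in Theorem 6.2. For each wave in (7.1), Lemma 2.3(a) gives
$$\Lambda^{-1}B(Z_0,2r)\subset\mathcal C_{l'}\cap\{2\le|Z|\le2^{j_0}\},$$
with $j_0$ fixed. We use Theorem 6.2(b), and remove $Y_l$ and $Q_k$ by (4.3). For $R_N\le R\le C_1h^{-1/2}$ this yields
$$m(R)\le C\sum_{j=1}^{j_0}m(2^jR)+C_NR^{s-N}\mathcal E+O(h^\infty),\tag{7.3}$$
where $C$ is independent of $N$.

For $R<R_N$ we have $m(R)\le C_N\mathcal E$ trivially. For $R>C_1h^{-1/2}$ we have $m(R)=O(h^\infty R^{-\infty})$, by (4.4). Thus $S_N=\sup_RR^{N-s}m(R)$ is finite, and
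$$S_N\le Cj_02^{s-N}S_N+C_N\mathcal E+O(h^\infty).$$
Take $N\ge s+d+2$ so large that $Cj_02^{s-N}\le1/2$. Then $m(R)\le R^{-d-2}(C\mathcal E+O(h^\infty))$. Since $w_l\le\langle Z\rangle^{-2s}+\langle Z\rangle^{2d+2}1_{\mathcal C_l}$, summing over $R$ proves the lemma. ∎

### 7.3. Proof of Proposition 7.1

Let $T=jT_1$. Apply Lemma 7.2 again, with $\epsilon,\delta$ given by Theorem 6.2 for this $T$. In the following chain, $C$ does not depend on $T$ or on the new family $Q_k$. Up to $O(h^\infty)$,
$$\begin{aligned}
e^{-\gamma T}\|Y_lu\|_{-s}&\le C\sum_{l'}\Big(\sum_k\|v_{kl'}(T)\|_{-s}^2\Big)^{1/2}&&\text{by (7.1), (4.3), (7.2)},\\
&\le Ce^{-\gamma'T}\sum_{l'}\Big(\sum_k\|Q_kY_{l'}u\|_{w_{l'}}^2\Big)^{1/2}&&\text{by Theorem 6.2(a), Lemma 4.2},\\
&\le Ce^{-\gamma'T}\mathcal E&&\text{by (4.3), Lemma 7.3}.
\end{aligned}$$
Summing over $l$ gives
$$\mathcal E\le Ce^{(\gamma-\gamma')T}\mathcal E+O(h^\infty).$$
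Fixing $T$ large, we obtain $\mathcal E=O(h^\infty)$. By (4.4), each $Y_lu$ is negligible, so $\mathrm{WF}(u)$ misses $K$.

The set $\mathrm{WF}(u)\subset\Gamma$ is closed and invariant. By (2.2), every backward orbit in $\Gamma$ accumulates on $K$. Hence $\mathrm{WF}(u)$ is empty, and $u$ is negligible. ∎

### 7.4. Completing the proof of Theorem 1

Enlarging $\chi$ and then $R_0$, we may assume that $\chi\mathcal R\chi$ has the same poles as $\mathcal R$ and that $\operatorname{supp}\chi\subset B_{R_0-1}$.

**A polynomial bound for smooth sources.** We claim that, for some $k$,
$$\|\mathcal R(\lambda)f\|_{L^2(\Omega_{R_0+2})}\le|\lambda|^k\|f\|_{H^k}\tag{7.4}$$
for all $f\in C^\infty(\overline\Omega)$ supported in $B_{R_0}$, and all non-resonant $\lambda$ with $\operatorname{Re}\lambda\ge k$ and $-\gamma\le\operatorname{Im}\lambda\le1$.

Otherwise there is a sequence $u=\mathcal R(\lambda)f$ with $\operatorname{Re}\lambda\to\infty$, with $f$ negligible and with $\|u\|_{L^2(\Omega_{R_0+2})}=1$. We may take it lacunary. By Lemma 3.3 and the invariance of $\mathrm{WF}(u)$, we have $\mathrm{WF}(u)\subset\Gamma$. This contradicts Proposition 7.1.

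**A polynomial bound in $L^2$.** If $\chi_1\in C_c^\infty$ equals $1$ near $\mathcal O\cup\operatorname{supp}f$, and $g=(1-\Delta)^{-1}f$, then
$$\mathcal R(\lambda)f=\chi_1g+\mathcal R(\lambda)f_1,\qquad f_1=(1+\lambda^2)\chi_1g+[\Delta,\chi_1]g.$$
Here $\|f_1\|_{H^{i+1}}\le C|\lambda|^2\|f\|_{H^i}$. Iterate $k$ times, with nested cut-offs supported in $B_{R_0}$, and use (7.4) and density. This gives $\|\chi\mathcal R(\lambda)\chi\|\le C|\lambda|^{3k}$ off the poles. A meromorphic function with such a bound has no poles in the region.

**The logarithmic bound.** We use the maximum principle, as in [B2]. Let $M=(3k+1)/\gamma$, and let $\mu$ be large and real. Consider
$$e^{-(\lambda-\mu)^2}e^{-iM(\lambda-\mu)\log\mu}\,\chi\mathcal R(\lambda)\chi$$
on the rectangle $|\operatorname{Re}\lambda-\mu|\le\mu/2$, $-\gamma\le\operatorname{Im}\lambda\le1/\log\mu$. Its norm is $O(\mu^{-1})$ on the bottom and the vertical sides. On the top side it is $O(\mu^{-1}\log\mu)$, because $\|\mathcal R(\lambda)\|\le|\operatorname{Im}\lambda^2|^{-1}$ there. Evaluating at $\operatorname{Re}\lambda=\mu$ gives (5.1). ∎

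## 8. Proof of Corollaries 1.1 and 1.2

### 8.1. Proof of Corollary 1.1

In odd dimensions the resonances are discrete in $\mathbb C$ and symmetric under $\lambda\mapsto-\bar\lambda$. There are none in $\operatorname{Im}\lambda\ge0$, see [DZ, Chapter 4]. Theorem 1 therefore gives the first statement.

We have
$$\psi(t)=\frac1{2\pi}\int_{\operatorname{Im}\lambda=1}e^{-i\lambda t}\mathcal R(\lambda)(\psi_1-i\lambda\psi_0)\,d\lambda.$$
On the domain of $\Delta^k$,
$$\mathcal R(\lambda)=-\sum_{i<k}\lambda^{-2i-2}(-\Delta)^i+\lambda^{-2k}\mathcal R(\lambda)(-\Delta)^k.$$
Section 7.4 and elliptic regularity bound the cut-off resolvent polynomially from $L^2$ to $H^1$. For large $k$ we may thus move the contour to $\operatorname{Im}\lambda=-\gamma$. The residues give the sum in (5.2). On the new contour the explicit powers of $\lambda$ integrate to zero, and the last term is $O(e^{-\gamma t})$, as is its time derivative. ∎

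### 8.2. Proof of Corollary 1.2

On the boundary of (5.3) we have $\mathsf n''=\mathsf bX''$, where $\mathsf b=2(|\nabla f|^2+4|X''|^2)^{-1/2}>0$. By (2.1), along every ray,
$$\frac{d^2}{dt^2}\frac{|X''|^2}2=|\dot X''|^2+\mathsf b|X''|^2\,d\kappa\ge0.\tag{8.1}$$
On a trapped ray this convex function is bounded, hence constant. Such a ray is not a line, so $d\kappa\ne0$, and therefore $X''=0$. This proves (NH1), with $\mathsf B=\mathsf bI$ and $\mathsf b\ge\mathsf b_0$.

Let $I$ be a time interval of length $2D$ on a trapped ray. The velocity changes by at most $\kappa(I)$ on $I$. Hence $D\ge2D(1-\kappa(I))$, so $\kappa(I)\ge1/2$. The transfer matrix over $I$ of the scalar equation $\ddot e=\mathsf be\,d\kappa$ is therefore, entry by entry, at least
$$\begin{pmatrix}1&2D\\\mathsf b_0/2&1\end{pmatrix}.$$
By Lemma 2.2 its entries are also bounded above. These matrices have determinant one and map the positive quadrant uniformly into its interior. The cone criterion gives (NH2), with the unstable direction inside the quadrant.

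Vectors in the quadrant grow at least like the powers of the top eigenvalue $1+\sqrt{D\mathsf b_0}$ of the displayed matrix. Since (2.3) consists of $d$ copies of the scalar equation, the bound on $\nu$ follows. ∎

## 9. The solid torus: Proof of Theorem 2

Let $\ell=r_2-r_1$ and $r=(X_1^2+X_2^2)^{1/2}$.

### 9.1. The value of $\nu$

By Corollary 1.2, $K$ is the billiard phase space of the disc $\{r\le\ell,\ X_3=0\}$, and $\mathsf B=1/r_1$. The angle of incidence $\vartheta$ is conserved. The chords have length $2\ell\cos\vartheta$. The transfer matrix of (2.3) over one chord and one reflection has trace $2+4\ell r_1^{-1}\cos^2\vartheta$. The Lyapunov exponent is therefore
$$\frac{\operatorname{arcsinh}\big(\sqrt{\ell/r_1}\,\cos\vartheta\big)}{\ell\cos\vartheta}.$$
On the gliding rays it is the limiting value $(\ell r_1)^{-1/2}$.

The function $\log|\det\Lambda_t|_{E_u}|$ is a continuous additive cocycle, so $\nu$ is the least exponent of an ergodic measure. The minimum is attained at $\vartheta=0$, and equals $2\gamma_\star$.

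### 9.2. A quasimode with complex frequency

Describe a ray crossing the axis by its height $X_3$ there and its vertical velocity $\zeta$. The return map to the axis is smooth near $0$, and $0$ is a hyperbolic fixed point. With $c=\sqrt{\ell r_2}>\ell$, a direct computation gives the unstable direction $X_3=c\zeta$ and the eigenvalue
$$\mu=\frac{c+\ell}{c-\ell}=e^{4\ell\gamma_\star}.$$
Write the local unstable curve as $X_3=S'(\zeta)$, with $S(0)=0$ and $S''(0)=c$.

For $a$ supported near $0$, the function
$$u=\int e^{i\lambda(X_3\zeta-S(\zeta))}J_0\big(\lambda r\sqrt{1-\zeta^2}\big)\,a(\zeta)\,d\zeta$$
solves $(\Delta+\lambda^2)u=0$ in $\mathbb R^3$. Writing the Bessel function as an angular average shows that $u$ is microlocalized on the lines which cross the axis on the unstable curve. Since $c>\ell$, near the disc these lines satisfy
$$X_3\,\Xi_3>0\quad\text{unless }X_3=0.\tag{9.1}$$

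Near $r=\ell$, the asymptotics of $J_0$ and stationary phase give
$$u\sim\lambda^{-1}\sum_\pm e^{i\lambda\phi_\pm}\sum_{k\ge0}\lambda^{-k}(D_k^\pm a)(\zeta_\pm).\tag{9.2}$$
Here $\zeta_\pm$ and $\phi_\pm$ are the critical point and critical value of $X_3\zeta-S(\zeta)\pm r\sqrt{1-\zeta^2}$. The $D_k^\pm$ are differential operators. At $(r,X_3)=(\ell,0)$, the factor $D_0^\pm$ has modulus $C(c\pm\ell)^{-1/2}$, with the same $C$ for both signs.

The unstable curve is invariant, so the rays of $\phi_+$ reflect into those of $\phi_-$. Hence $\phi_+-\phi_-=2\ell$ and $\partial_{\mathsf n}\phi_+=-\partial_{\mathsf n}\phi_-\ne0$ on $\partial\Omega$. On $\partial\Omega$ we also have $\zeta_+=F(\zeta_-)$, where $F(0)=0$ and $F'(0)=\mu^{-1}$.

With $\beta=e^{2i\lambda\ell}$, either boundary condition becomes the formal equation
$$a-\beta\,\mathsf g\cdot(a\circ F)+\sum_{k\ge1}\lambda^{-k}\big(D_ka+\beta\,(D_k'a)\circ F\big)=0,$$
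where $\mathsf g$ is smooth, $|\mathsf g(0)|=\mu^{-1/2}$, and $D_k,D_k'$ are differential operators.

We solve it on a fixed interval around $0$, with $a\sim\sum\lambda^{-k}a_k$ and $\beta\sim\sum\lambda^{-k}\beta_k$. At leading order take
$$\beta_0=1/\mathsf g(0),\qquad a_0=\prod_{i\ge0}\big(\beta_0\,\mathsf g\circ F^i\big).$$
At order $k$, put $a_k=a_0c_k$. The equation becomes $c_k-c_k\circ F=\beta_k/\beta_0+e_k$, with $e_k$ already known. Choose $\beta_k$ so that the right side vanishes at $0$, and sum it over the iterates of $F$. The product and the sums converge in $C^\infty$, because $F$ is a contraction.

Next solve $e^{2i\lambda\ell}\sim\sum\beta_k\lambda^{-k}$ in powers of $1/j$, and apply Borel's lemma. We obtain
$$\lambda_j=\frac{\pi j}\ell+\frac{\log\beta_0}{2i\ell}+O(j^{-1}),\qquad\operatorname{Im}\lambda_j\to-\frac{\log\mu}{4\ell}=-\gamma_\star.$$
Take for $a$ a Borel sum of the $a_k$, multiplied by a cut-off equal to $1$ near $0$. After a negligible correction, $u$ satisfies the boundary condition near the disc, and $(\Delta+\lambda_j^2)u$ is negligible there.

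### 9.3. Completing the proof

Let $\chi$ be a cut-off to a thin neighbourhood of the disc, equal to $1$ near it and depending only on the coordinate $z$ of Lemma 2.1. Then $\chi u$ satisfies the boundary condition. By (9.1), the function $f=(-\Delta-\lambda_j^2)(\chi u)$ is carried by a compact set on which
$$|X_3|\ge z_1>0,\qquad X_3\,\Xi_3>0.$$

Let $g=\chi_1\bar u$. Here $\chi_1\ge0$ is a bump function at an interior point of the disc where (9.2) holds, supported in $\Omega\cap\{|X_3|<z_1\}\cap\{\chi=1\}$. By (9.2) and non-stationary phase for the cross terms, $\int\chi ug\ge c_0|\lambda_j|^{-2}$ for some $c_0>0$.

Suppose that (5.4) holds along a subsequence, which we may take lacunary. By Lemma 3.3, $\tilde u=\mathcal R(\lambda_j)g$ is tempered. Green's formula gives
$$\int\chi u\,g=\int f\,\tilde u=\langle\tilde u,\bar f\rangle.$$
On the carrier of $\bar f$ we have $|X_3|\ge z_1$ and $X_3\,\Xi_3<0$. By (8.1), the backward rays from this set escape to infinity without passing over $\operatorname{supp}g$. By Lemma 3.3 and Proposition 3.2(a), this set misses $\mathrm{WF}(\tilde u)$. Lemma 3.1(b) then gives $\langle\tilde u,\bar f\rangle=O(h^\infty)$, a contradiction.

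Thus (5.4) fails, and so does (5.1) for $\gamma>\gamma_\star$. If a finite expansion (5.2) held for such a $\gamma$, its Laplace transform in $t$, with data $(0,g)$, would give (5.4) for large $j$. Hence it fails too. ∎

## Appendix A. The commutation estimate

We prove Proposition 6.1. All identities below hold modulo $O(h^\infty)$.

Let $B=\mathrm{Op}(b)$, and let $\mathsf q$ be the quadratic form of $P$. The operator $B$ acts only in $z$, so it preserves the form domain, $H^1_0$ or $H^1$. By Lemma 4.1(c), $Bv$ has the same carrier as $v$, and the cut-offs to $\mathcal U$ can be ignored. Therefore
$$\frac d{dt}\langle Bv,v\rangle=\langle\mathrm{Op}(\partial_tb)v,v\rangle+2\operatorname{Re}\langle B\mathcal Lv,v\rangle+\frac1{ih}\big(\mathsf q(v,Bv)-\mathsf q(Bv,v)\big).\tag{A.1}$$

Use Cartesian coordinates $x$ on $U\subset\Pi$, and write $p=\sum_{|\alpha|,|\beta|\le1}p_{\alpha\beta}(x,z,\zeta)\xi^{\alpha+\beta}$ with $p_{\alpha\beta}=p_{\beta\alpha}$. Put $v_\alpha=(hD_x)^\alpha v$. Integrating by parts in $z$ only, we have
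$$\mathsf q(f,g)=\sum_{\alpha,\beta}\big\langle\mathrm{Op}\big((p_{\alpha\beta}+hp^1_{\alpha\beta})(x,h^{1/2}Z)\big)f_\alpha,\,g_\beta\big\rangle.$$
The lower order terms $p^1_{\alpha\beta}$ include those coming from the density $\varrho$.

We may cut off $p^1_{\alpha\beta}$ and $p_{\alpha\beta}-p_{\alpha\beta}(x,0,0)$ in $(z,\zeta)$, outside a convex neighbourhood of $0$ and of the carrier. All coefficients then have bounded derivatives, the form (2.5) is kept, and $A$ is unchanged near the carrier.

Since $B$ commutes with $hD_x$, the last term of (A.1) equals
$$\sum_{\alpha,\beta}\Big\langle\frac ih\big[\mathrm{Op}(p_{\alpha\beta}+hp^1_{\alpha\beta}),B\big]v_\alpha,\,v_\beta\Big\rangle.\tag{A.2}$$
Write $A_{ij}=\sum A_{ij}^{\alpha\beta}\xi^{\alpha+\beta}$. By (2.6), the Poisson bracket of $h^{-1}p_{\alpha\beta}(x,h^{1/2}Z)$ with $b$ is
$$\sum_{i,j}A^{\alpha\beta}_{ij}(x,h^{1/2}Z)\,Z_j\partial_ib.$$
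Each $Z$-derivative of a coefficient gains $h^{1/2}$. The Weyl calculus therefore gives
$$\frac ih\big[\mathrm{Op}(p_{\alpha\beta}+hp^1_{\alpha\beta}),B\big]=\sum_{i,j}\mathrm{Op}(Z_j\partial_ib)\,\mathrm{Op}(A_{ij}^{\alpha\beta})+\mathrm{Op}\big(h^{3/8}S(w)\big).$$
The remainder has three sources: the third order remainder of the Weyl commutator, the term $p^1_{\alpha\beta}$, and the factorization of the product. Each gains $h^{1/2}$ against the loss $h^{-1/8}$ allowed for $b$. By Lemma 4.1(a) and (4.5), the remainder contributes $O(h^{1/4})\|v\|_w^2$ to (A.2).

In the main term we integrate by parts in $x$. By (2.5), the coefficients $A_{ij}^{\alpha\beta}$ have no component along $\nabla x_1$ near the boundary, so no boundary term arises. We obtain
$$\sum_{i,j}\langle\hat A_{ij}v,\mathrm{Op}(Z_j\partial_ib)v\rangle,\qquad\hat A_{ij}=\sum_{\alpha,\beta}(hD_x)^\beta\,\mathrm{Op}(A_{ij}^{\alpha\beta})\,(hD_x)^\alpha.$$
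The operator $\hat A_{ij}$ has principal symbol $A_{ij}$, and it is tangential near $\partial\Omega$.

Cover $[-\delta,T]$ by finitely many short intervals. On each of them, Lemma 3.1 gives test operators with $v=\sum Q_kv$ and with $|A-A(t)|\le2\epsilon$ on the supports of their symbols. Set
$$E_{ij}=\big(\hat A_{ij}-A_{ij}(t)\big)\sum_kQ_k.$$
Grouping the terms by chart, $E_{ij}$ is a sum of a fixed number of test operators with principal symbols bounded by $2\epsilon$. It therefore satisfies (4.2), with $M$ a fixed multiple of $\epsilon$. Since $\hat A_{ij}v=A_{ij}(t)v+E_{ij}v$, substitution in (A.1) gives (6.1). ∎

## References

[BT] V. Baladi and M. Tsujii, *Anisotropic Hölder and Sobolev spaces for hyperbolic diffeomorphisms*, Ann. Inst. Fourier 57 (2007).

[B1] N. Burq, *Décroissance de l'énergie locale de l'équation des ondes pour le problème extérieur et absence de résonance au voisinage du réel*, Acta Math. 180 (1998).

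[B2] N. Burq, *Smoothing effect for Schrödinger boundary value problems*, Duke Math. J. 123 (2004).

[CSGS] S. N. Chandler-Wilde, E. A. Spence, A. Gibbs and V. P. Smyshlyaev, *High-frequency bounds for the Helmholtz equation under parabolic trapping and applications in numerical analysis*, SIAM J. Math. Anal. 52 (2020).

[D] S. Dyatlov, *Spectral gaps for normally hyperbolic trapping*, Ann. Inst. Fourier 66 (2016).

[DZ] S. Dyatlov and M. Zworski, *Mathematical theory of scattering resonances*, AMS, 2019.

[FT] F. Faure and M. Tsujii, *Prequantum transfer operator for symplectic Anosov diffeomorphism*, Astérisque 375 (2015).

[Ge] C. Gérard, *Asymptotique des pôles de la matrice de scattering pour deux obstacles strictement convexes*, Mém. Soc. Math. France 31 (1988).

[GS] C. Gérard and J. Sjöstrand, *Résonances en limite semiclassique et exposants de Lyapunov*, Comm. Math. Phys. 116 (1988).

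[Gr] K. Gröchenig, *Time-frequency analysis of Sjöstrand's class*, Rev. Mat. Iberoam. 22 (2006).

[H] L. Hörmander, *The analysis of linear partial differential operators III*, Springer, 1985.

[I1] M. Ikawa, *Decay of solutions of the wave equation in the exterior of two convex obstacles*, Osaka J. Math. 19 (1982).

[I2] M. Ikawa, *On the poles of the scattering matrix for two strictly convex obstacles*, J. Math. Kyoto Univ. 23 (1983).

[I3] M. Ikawa, *Decay of solutions of the wave equation in the exterior of several convex bodies*, Ann. Inst. Fourier 38 (1988).

[L] G. Lebeau, *Équation des ondes amorties*, in Algebraic and geometric methods in mathematical physics, Kluwer, 1996.

[Me] R. B. Melrose, *Spectral and scattering theory for the Laplacian on asymptotically Euclidian spaces*, in Spectral and scattering theory, Dekker, 1994.

[MS] R. B. Melrose and J. Sjöstrand, *Singularities of boundary value problems I, II*, Comm. Pure Appl. Math. 31 (1978) and 35 (1982).

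[NZ] S. Nonnenmacher and M. Zworski, *Decay of correlations for normally hyperbolic trapping*, Invent. Math. 200 (2015).

[PS] V. Petkov and L. Stoyanov, *Geometry of the generalized geodesic flow and inverse spectral problems*, 2nd ed., Wiley, 2017.

[QW] R. Quirchmayr and A. Waters, *A Pöschl–Teller approximation to the wave equation outside a torus*, arXiv:2505.15264.

[R] J. Ralston, *Solutions of the wave equation with localized energy*, Comm. Pure Appl. Math. 22 (1969).

[Vac] L. Vacossin, *Spectral gap for obstacle scattering in dimension 2*, arXiv:2201.08259, and *Resolvent estimates in strips for obstacle scattering in 2D and local energy decay for the wave equation*, arXiv:2211.17003.

[Vas] A. Vasy, *Propagation of singularities for the wave equation on manifolds with corners*, Ann. of Math. 168 (2008).

[WZ] J. Wunsch and M. Zworski, *Resolvent estimates for normally hyperbolic trapped sets*, Ann. Henri Poincaré 12 (2011).

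[Z] M. Zworski, *Semiclassical analysis*, AMS, 2012.
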